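\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\allowdisplaybreaks[4]

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\W}{\mathfrak W}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}

\title[Global Solution with Large Entropy Variation]{Global Solution to the One-Dimensional Compressible Euler Equations with Large Entropy Variation}
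\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full Euler system of gas dynamics on the line is studied for a general equation of state. Global entropy solutions of bounded variation, Lipschitz continuous in $L^1$ with respect to the data, are constructed for small $BV$ perturbations of a gas at rest whose entropy is any function with integrable derivative. Neither the oscillation nor the total variation of the entropy has to be small. The proof rests on uniform estimates for linear systems with variable coefficients, in which a cross term between the two acoustic families reveals the escape of the reflected waves.
\end{abstract}

\maketitle

\section{Introduction}

A gas at rest under a uniform pressure stays at rest, however unevenly its temperature is distributed. Sound that travels through such a gas is partly reflected wherever the temperature changes, and at the same time it steepens into shocks. In the Lagrangian mass coordinate, plane motions of this kind obey the Euler equations \cite{Daf}:
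\begin{subequations}\label{e1}
\begin{align}
&v_t-u_x=0,\\
&u_t+p_x=0,\\
&\big(e+\tfrac12u^2\big)_t+(pu)_x=0,
\end{align}
\end{subequations}
where $v$ is the specific volume, $u$ the velocity and $e$ the internal energy, all functions of $x\in\R$ and $t>0$. The pressure $p(v,e)$ and the entropy $S(v,e)$ are smooth on an open set $\mathcal O\subset\R^2$, and we assume only that
$$c^2:=pp_e-p_v>0,\qquad S_e>0,\qquad S_v=pS_e .$$
The function $c>0$ is the Lagrangian sound speed. The ideal gas $p=(\gamma-1)e/v$ is included for every $\gamma>1$. Writing $U=(v,u,e)$, we prescribe
\begin{equation}\label{ic}
U|_{t=0}=U_0 .
\end{equation}

The system \eqref{e1} couples two acoustic families, of speeds $\pm c$, to an entropy field of speed zero. Every state with constant velocity and constant pressure is stationary, so the equilibria form a family parametrized by an arbitrary function $S(x)$.

For data of small total variation, global solutions go back to Glimm \cite{Gl}. Their $L^1$ stability was proved by Bressan, Liu and Yang \cite{BLY}, and Bianchini and Bressan \cite{BB} obtained them as limits of artificial viscosity for all strictly hyperbolic systems. For recent work on uniqueness and on the inviscid limit, again with small variation, we refer to \cite{BG,CKV}. Whether large variation stays bounded is a long-standing question, see \cite[Section 4]{Br}. For general $3\times3$ systems it may blow up \cite{Je}.

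Concerning \eqref{e1} with large data, Liu \cite{Liu} and Temple \cite{Te} treated gases for which $\gamma-1$ times the total variation is small. Small perturbations of finitely many strong waves, contact discontinuities among them, were studied in \cite{Sc,CS,Le} under conditions on the reflection coefficients. For a model with a stationary phase field, Amadori and Corli \cite{AC} obtained global solutions when a weighted variation of that field lies below an explicit bound. The closest result to ours is due to Temple and Young \cite{TY}. They allow arbitrarily large total variation and reach any prescribed finite time, provided that the oscillation of the data is small enough. Their bound on the variation grows with time. To our knowledge, global existence in $BV$ near an equilibrium with an arbitrary smooth entropy profile has remained open, even for the ideal gas.

We prove it here for every profile with $S'\in L^1(\R)$. The system is invariant under
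\begin{equation}\label{si}
U(t,x)\mapsto U(lt,lx),
\end{equation}
and the total variations in $x$ and in $t$ are critical norms for this scaling. The difficulty is that reflection by the background is a linear effect of large size. An interaction functional counts every reflected wave with its absolute value, and the series of multiple reflections then diverges once the variation of $\log c$ is large. Cancellations must therefore be used, and they must survive the formation of shocks.

We take the distinction between low and high frequencies from the work of Hu and Wu \cite{HW} on compressible liquid crystals, which builds on Danchin \cite{Da}, and our plan resembles theirs. One works in a critical norm and keeps the variable coefficients inside the linear operators. One then adds a cross term, acting differently on low and high frequencies, which reveals a damping that neither unknown shows by itself. Here the cross term couples the two acoustic families. It is of order $-1$ at high frequencies, which makes it insensitive to shocks, and of order $0$ at low frequencies, where it sums all the reflections.

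Several other known ideas enter. Dafermos \cite{Daf2} used a nonlocal change of unknown to redistribute damping in $BV$. Our cross term solves the Riccati equation of invariant imbedding \cite{BW}, and we construct it from Jost solutions in a Wiener algebra, as in inverse scattering \cite{FT}. The positivity of one-way viscoelastic propagators is classical for constant coefficients \cite{Pr}. Our two interaction estimates are nonlocal analogues of the transversal and area functionals of \cite{BB}.

Section 2 collects the operators and function spaces that we need. In Section 3 we regularize \eqref{e1}, split it exactly into one-way equations, and state Theorem \ref{MT}. Section 4 contains the linear estimates. Global existence is proved in Section 5, and continuous dependence in Section 6.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on the equation of state and on the equilibrium under consideration. In particular, $C$ depends neither on the length $T$ of the time interval nor on the regularization. We put $\|f\|_{BV}=\|f\|_{L^\infty}+\TV(f)$.

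A function $f(t,y)$ on $(-\infty,T]\times\R$ is called \emph{causal} if it vanishes for $t\le0$, is smooth in $t$, and is $C^1$ in $y$ together with its $t$-derivatives. We set
$$|f|_T=\int_0^T|f|\,dt,\qquad \|f\|_1=\int_\R|f|_T\,dy,\qquad \|f\|_{\infty,1}=\sup_y|f|_T .$$
Interactions are measured by functions of two times. Let
$$(f\otimes g)(r,s,y)=f(r,y)g(s,y),\qquad f\wedge g=f\otimes g-g\otimes f,$$
and, with $\phi(r)=e^{-|r|/4}$,
$$\|Y\|_\star=\int_\R\int_0^T\!\!\int_0^T\phi(r-s)|Y(r,s,y)|\,dr\,ds\,dy .$$

\begin{Definition}
For a smooth function $\lambda(t,y)$ and $s<t$, let
$$E(t,s)=\exp\Big(-\int_s^t\lambda(r,y)\,dr\Big),\qquad M(t,s)=\frac{E(t,s)}{\sqrt{\pi(t-s)}} .$$
For each $y$ we define
$$\M f(t)=\int_{-\infty}^tM(t,s)f(s)\,ds,\qquad \J f(t)=\int_{-\infty}^tE(t,s)f(s)\,ds,\qquad \cL=\p_t\M .$$
The operators corresponding to $\lambda\equiv1$ are $\M_0$ and $\cL_0$. Subscripts on an operator denote commutators: $\M_y=[\p_y,\M]$ and $\M_t=[\p_t,\M]$.
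\end{Definition}

\begin{Proposition}\label{p21}
On causal functions the following properties hold.
\begin{itemize}
\item[(i)] $\M^2=\J=(\p_t+\lambda)^{-1}$, and $\M$ has the inverse $\N=\M(\p_t+\lambda)$.
\item[(ii)] For $j\in\{t,y\}$,
\begin{align*}
\M_jf(t)&=-\iint_{s<r<t}M(t,s)\,\lambda_j(r)f(s)\,dr\,ds,\\
\N_jf(t)&=\iint_{s<r<t}\frac{M(t,s)}{2(t-s)}\,\lambda_j(r)f(s)\,dr\,ds .
\end{align*}
\item[(iii)] Let $|\lambda-1|\le\eta\le\frac14$. Then $\M$ and $\J$ are bounded for $|\cdot|_T$, for $\sup_t|\cdot|$, for $\sup_t\|\cdot\|_{L^1_y}$ and, acting on either time variable, for $\|\cdot\|_\star$. Moreover, with $\D=\M-\M_0$,
\begin{equation}\label{D}
|\D f|_T+|\p_t\D f|_T\lesssim\eta|f|_T,\qquad |\M_tf|_T\lesssim|\lambda_t|_T\sup_t|f| .
\end{equation}
\end{itemize}
\end{Proposition}

\begin{proof}
Let $\Lambda=\int_0^t\lambda$, let $I^{1/2}$ be the Riemann--Liouville half-integral, and let
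$$D^{1/2}f(t)=\frac1{2\sqrt\pi}\int_{-\infty}^t\frac{f(t)-f(s)}{(t-s)^{3/2}}\,ds$$
be its inverse. Then $\M=e^{-\Lambda}I^{1/2}e^{\Lambda}$, which gives (i) and $\N=e^{-\Lambda}D^{1/2}e^\Lambda$. It follows that $\M_j=[\M,\Lambda_j]$ and $\N_j=[\N,\Lambda_j]$, and this is (ii).

For (iii), put $\tau=t-s$. We have $E\le e^{-3\tau/4}$ and $\phi(r\pm\tau)\le e^{\tau/4}\phi(r)$, so the boundedness is clear. Also $|E-e^{-\tau}|\le\eta\tau e^{-3\tau/4}$. Hence the kernel of $\D$ vanishes at $\tau=0$, and both this kernel and its $t$-derivative are
\begin{equation}\label{Dker}
O\big(\eta\,\tau^{-1/2}(1+\tau)e^{-3\tau/4}\big).
\end{equation}
This gives the first inequality in \eqref{D}. The second follows from (ii).
\end{proof}

\begin{Definition}
The Wiener algebra $\W$ consists of the functions
$$\varphi(z)=\varphi_0+\int_0^\infty e^{-z\xi}\varphi_1(\xi)\,d\xi,\qquad \operatorname{Re}z\ge0,$$
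with $\varphi_0\in\mathbb C$ and $\varphi_1\in L^1$. It is a Banach algebra for the norm $\|\varphi\|_\W=|\varphi_0|+\|\varphi_1\|_{L^1}$. This norm is invariant under dilations of $z$.
\end{Definition}

We shall use Wiener's theorem \cite{GRS}: if $\varphi\in\W$ and $\inf_{\operatorname{Re}z\ge0}|\varphi(z)|>0$, then $1/\varphi\in\W$. The next lemma supplies the cross term.

\begin{Lemma}\label{ric}
Let $\bar\ka\in L^1(\R)$ be real. There are $r_0,K_0>0$ with the following property. For every real $\ka_1\in C_c^\infty(\R)$ with $\|\ka_1-\bar\ka\|_{L^1}\le r_0$, there is $\beta\in C^1(\R;\W)$, vanishing near $y=-\infty$, such that $z\beta\in C(\R;\W)$ and
\begin{equation}\label{ric1}
\p_y\beta=-2z\beta+\ka_1-\ka_1\beta^2,\qquad \sup_y\|\beta(y)\|_\W\le K_0 .
\end{equation}
\end{Lemma}

\begin{proof}
For $\varphi\in L^1(\R;\W)$, put
$$\mathcal I\varphi(y)=\int_{-\infty}^ye^{-2z(y-y')}\varphi(y')\,dy' .$$
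The constant part of $\varphi$ contributes the Laplace transform of $\frac12\varphi_0(y-\xi/2)$, and the other part contributes an integral of translates of $\varphi_1(y')$. Therefore $\mathcal I\varphi\in C(\R;\W)$ and $\|\mathcal I\varphi(y)\|_\W\le\int_{-\infty}^y\|\varphi\|_\W$.

For real $\ka\in L^1$, successive approximation and Gronwall's inequality show that
$$m_+=1+\int_{-\infty}^y\ka m_-,\qquad m_-=\mathcal I(\ka m_+)$$
has a unique bounded continuous $\W$-valued solution. It depends continuously on $\ka\in L^1$, uniformly in $y$, and $m_+$ extends continuously to $y\in[-\infty,\infty]$. For fixed $z$,
$$\p_ym_+=\ka m_-,\qquad \p_ym_-=-2zm_-+\ka m_+,$$
and we obtain the energy identity
$$\p_y\big(|m_+|^2-|m_-|^2\big)=4\operatorname{Re}z\,|m_-|^2\ge0 .$$
Thus $|m_+|\ge1$, and each $m_+(y)$ is invertible in $\W$.

For $\ka=\bar\ka$ the inverses are bounded, since $[-\infty,\infty]$ is compact. By a Neumann series they remain uniformly bounded for $\|\ka-\bar\ka\|_{L^1}\le r_0$, if $r_0$ is small. For $\ka=\ka_1$, the function $\beta=m_-/m_+$ then satisfies \eqref{ric1}. Its regularity follows from the integration by parts
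$$2zm_-=\ka_1m_+-\mathcal I\big(\p_y(\ka_1m_+)\big). \qedhere$$
\end{proof}

\begin{Remark}
Taking absolute values in \eqref{ric1} gives only $\|\beta\|_\W\le\tan\int|\ka_1|$, which requires $\|\ka_1\|_{L^1}<\pi/2$. The energy identity and Wiener's theorem remove this restriction.
\end{Remark}

\section{Reformulation of the System \eqref{e1} and Main Result}

\begin{Definition}
An \emph{equilibrium} is a function $\bar U=(\bar v(x),0,\bar e(x))$ such that $(\bar v,\bar e)$ is absolutely continuous, has its derivative in $L^1(\R)$, takes its values in a compact subset of $\mathcal O$, and makes $p(\bar v,\bar e)$ constant.

An \emph{entropy solution} is a function $U\in C([0,\infty);L^1_{loc})$, with values in a compact set of states, which satisfies \eqref{ic}, and satisfies \eqref{e1} and $\p_tS(v,e)\ge0$ in the sense of distributions.
\end{Definition}

Fix an equilibrium $\bar U$. For the moment, let $U_0$ be smooth and constant near each of $\pm\infty$, with
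\begin{equation}\label{small}
\|U_0-\bar U\|_{BV}\le\delta
\end{equation}
for a small $\delta>0$. Put $\sigma_0=-p(v_0,e_0)$ and $c_0=c(v_0,e_0)$. Then
\begin{equation}\label{data}
\|u_0'\|_{L^1}+\|\sigma_0'\|_{L^1}\lesssim\delta,\qquad \|v_0'\|_{L^1}+\|e_0'\|_{L^1}\lesssim1 .
\end{equation}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $\e>0$ we consider
\begin{subequations}\label{e2}
\begin{align}
&v_t=u_x-\big(1-\chi(t/\e)\big)u_0',\\
&u_t=\sigma_x-\big(1-\chi(t/\e)\big)\sigma_0',\label{e2b}\\
&e_t=\sigma v_t,\qquad \sigma=-p(v,e)+\e c_0^2(x)\,v_t,\label{e2c}
\end{align}
\end{subequations}
with $U=U_0$ for $t\le0$. The forcing holds the gas in its initial state for negative times and is absent for $t\ge\e$. Using \eqref{si} we set $\e=1$. This dilates the data but does not affect \eqref{data}.

Denote
$$w=v_t,\qquad a=u_t,\qquad b=\sigma_t,\qquad \cC(v,e,\sigma)=-p_v-\sigma p_e,\qquad \lambda=\cC/c_0^2 .$$
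Note that $\lambda=1$ for $t\le0$. Differentiating $c_0^2w=\sigma+p$ in time gives $c_0^2(\p_t+\lambda)w=b$. Hence
\begin{equation}\label{ab}
w=c_0^{-2}\J b,\qquad a_x=w_t-\chi'u_0',\qquad b_x=a_t-\chi'\sigma_0' .
\end{equation}

The system \eqref{e2} is semilinear. Indeed, with $w=(\sigma+p)/c_0^2$, it is equivalent to
$$v_t=w,\qquad e_t=\sigma w,\qquad \sigma_t=c_0^2\big((\sigma-\sigma_0)_{xx}+\chi\sigma_0''+\chi'u_0'\big)+\cC w,$$
and $u$ is recovered from \eqref{e2b}. In terms of $Z=(v-v_0,e-e_0,\sigma-\sigma_0)$, the nonlinear terms contain no derivatives and vanish at $Z=0$. The forcing is smooth and compactly supported in $x$. The usual contraction argument in $W^{1,1}$ and Moser's inequality therefore give a unique maximal solution, with $Z\in C^\infty([0,T^*);W^{k,1})$ for every $k$. It continues as long as $\|Z\|_{L^\infty}$ stays small, and it depends smoothly on parameters. In particular, for $T<T^*$ the space-time norms used below are finite, and all derivatives of $Z$ tend to zero as $|x|\to\infty$.

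We now introduce the travel time, the reflection coefficient and normalized unknowns:
$$y=\int_0^x\frac{dx'}{c_0(x')},\qquad \ka=\tfrac12\p_y\log c_0,\qquad A=c_0^{1/2}a,\qquad B=c_0^{-1/2}b .$$
The measures $dx$ and $dy$ are comparable. The equations \eqref{ab} become
\begin{equation}\label{AB}
A_y=\p_t\J B+\ka A+f_1,\qquad B_y=A_t-\ka B+f_2,
\end{equation}
with $f_1=-c_0^{3/2}\chi'u_0'$ and $f_2=-c_0^{1/2}\chi'\sigma_0'$. Since $\J=\M^2$ exactly, it is natural to put
\begin{equation}\label{gh}
g_\pm=\N A\pm B,\qquad h_\pm=\M g_\pm=A\pm\M B .
\end{equation}
Using $\N\p_t=\p_t\N-\N_t$ and $\M\p_t=\p_t\M-\M_t$, we find from \eqref{AB} that
\begin{subequations}\label{e3}
\begin{align}
\p_yg_\pm\mp\cL g_\pm&=\ka g_\mp+F_\pm,\label{e3g}\\
\p_yh_\pm\mp\cL h_\pm&=\ka h_\mp+G_\pm,
\end{align}
\end{subequations}
where
\begin{equation}\label{FG}
\begin{split}
F_\pm&=(\N_yA-\N_t\J B)+\N f_1\pm f_2,\\
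G_\pm&=\pm(\M_yB-\M_tA)+f_1\pm\M f_2 .
\end{split}
\end{equation}
We regard \eqref{e3} as evolution equations in $y$, forward for the minus sign and backward for the plus sign. The gain is twofold: $-\cL$ generates contractions in $L^1(dt)$, and the terms in parentheses in \eqref{FG} will turn out to be wave interactions.

Finally, let $\bar\ka\in L^1$ be formed from $\bar c=c(\bar v,\bar e)$ as $\ka$ is from $c_0$. Before the dilation, $\ka(y)=\frac12c_0'(x(y))$ and $\bar\ka(y)=\frac12\bar c'(\bar x(y))$, where
$$\|c_0'-\bar c'\|_{L^1}\lesssim\delta,\qquad |x(y)-\bar x(y)|\lesssim\delta|y| .$$
Approximate $\bar c'$ in $L^1$ by continuous functions of compact support. This shows that, in the dilated variables,
\begin{equation}\label{kap}
\|\ka-\e\bar\ka(\e\,\cdot)\|_{L^1}\to0\quad\text{as }\delta\to0,\quad\text{uniformly in $U_0$ and $\e$.}
\end{equation}

We can now state our result. Its data need not be smooth, and their limits at $\pm\infty$ need not agree.

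\begin{Theorem}\label{MT}
Let $\bar U$ be an arbitrary equilibrium. There are positive constants $\eta$ and $\Gamma$, depending only on $\bar U$ and on the equation of state, with the following property. To every $U_0$ with $\delta:=\|U_0-\bar U\|_{BV}\le\eta$ one can assign a global entropy solution $U$ of \eqref{e1}--\eqref{ic} such that, for all $s,t\ge0$,
\begin{gather}
\|U(t)-\bar U\|_{BV}\le\Gamma\delta,\qquad \|U(t)-U(s)\|_{L^1}\le\Gamma\delta|t-s|,\label{m1}\\
\TV\big(U(\cdot,x);(0,\infty)\big)\le\Gamma\delta\quad\text{for a.e. }x .\label{m2}
\end{gather}
The solutions assigned to two data $U_0^0$ and $U_0^1$ satisfy
\begin{equation}\label{m3}
\|U^1(t)-U^0(t)\|_{L^1}\le\Gamma\|U_0^1-U_0^0\|_{L^1},\qquad t\ge0 .
\end{equation}
As $t\to\infty$, $U(t)$ converges in $L^1_{loc}$ to a state with constant velocity and constant pressure.
\end{Theorem}

\begin{Remark}
For the ideal gas, every $\gamma>1$, every constant pressure and every entropy profile with $S'\in L^1$ are allowed. The perturbation may contain jumps in all three variables. Genuine nonlinearity is not used.
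\end{Remark}

\begin{Remark}
The constants depend on the profile $\bar U$, and not only on its total variation. Large jumps of the entropy and large acoustic waves are not covered. We do not claim uniqueness in the class of all entropy solutions.
\end{Remark}

\section{Uniform Estimates for Linear Systems with Variable Coefficients}

In this section $\lambda$ is a given smooth function. We begin with the uncoupled equations. We call a causal function $f$ a \emph{$\pm$-wave} if $|f(\cdot,y)|_T\to0$ as $y\to\pm\infty$, and we then write
$$[f]_\pm=\|\p_yf\mp\cL f\|_1 .$$

\begin{Proposition}\label{p1}
There is an absolute constant $\eta_0\in(0,\frac14]$ such that the following holds if $|\lambda-1|\le\eta_0$. Every $\pm$-wave satisfies
\begin{gather}
|f(\cdot,y)|_T\le\int_{\pm(y'-y)>0}|\p_yf\mp\cL f|_T\,dy',\label{l1}\\
\sup_{t\le T}\int_\R|\M f(t,y)|\,dy\le[f]_\pm .\label{flux}
\end{gather}
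Two waves of the same sign satisfy
\begin{equation}\label{same}
\|f\wedge\tilde f\|_\star\lesssim[f]_\pm[\tilde f]_\pm,
\end{equation}
and two waves of opposite signs satisfy
\begin{equation}\label{opp}
\|f\otimes\tilde f\|_\star\lesssim[f]_\mp[\tilde f]_\pm .
\end{equation}
\end{Proposition}

\begin{proof}
Reversing $y$ exchanges the signs, so let $f$ be a minus-wave and put $F=\p_yf+\cL f$. For $t>T$ we extend $\lambda$ by $1$ and $F$ by $0$.

{\bf Step 1: The Evolution Operator.}\quad Let $\M_2$ correspond to $\lambda\equiv2$. Then
$$-\cL=-(\p_t+2)^{1/2}+\cK,\qquad \cK=2\M_2-\p_t(\M-\M_2).$$
With $\tau=t-s$, the kernel of $\cK$ is
$$k(t,s)=\frac1{\sqrt{\pi\tau}}\Big(\lambda(t)E+\frac{E-e^{-2\tau}}{2\tau}\Big).$$
It satisfies $0\le k\lesssim\tau^{-1/2}e^{-3\tau/4}$ and $\int_s^\infty k\,dt=\sqrt2$. The semigroup generated by $-(\p_t+2)^{1/2}$ is convolution with
$$Q_y(\tau)=\frac{y}{2\sqrt\pi}\,\tau^{-3/2}e^{-2\tau-y^2/(4\tau)}\mathbf 1_{\tau>0},\qquad \int Q_y=e^{-\sqrt2y}.$$
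The Dyson series in $\cK$ thus defines evolution operators $P(y,y')$, $y\ge y'$, on finite measures. They are positive, preserve mass, and move mass only towards later times. Variation of constants gives
\begin{equation}\label{duh}
f(y)=\int_{-\infty}^yP(y,y')F(y')\,dy'
\end{equation}
for $t\le T$. We use \eqref{duh} to extend $f$ to all times.

Let $P_s$ be the probability measure $P(y+1,y)\delta_s$, and let $P^0_s$ be the same measure for $\lambda\equiv1$. The first term of the series gives
\begin{equation}\label{minor}
P_s\ge Q_1(t-s)\,dt .
\end{equation}
The series also converges in the space of measures with weight $e^{t/4}$. By \eqref{Dker}, replacing $\lambda$ by $1$ changes $\cK$ by $O(\eta_0)$ in that space. Hence
\begin{equation}\label{close}
\int e^{(t-s)/4}\,dP_s\lesssim1,\qquad \int e^{(t-s)/4}\,d|P_s-P_s^0|\lesssim\eta_0 .
\end{equation}

{\bf Step 2: Mass and Flux.}\quad Formula \eqref{duh} implies \eqref{l1}. From now on we may assume $\|F\|_1<\infty$. Let $f^*\ge|f|$ be given by \eqref{duh} with $|F|$ in place of $F$. It solves $\p_yf^*+\p_t\M f^*=|F|$ weakly. Test this equation with $\int_t^\infty\psi$, where $\psi\ge0$ is a test function of unit mass. We get
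$$\iint\psi\,\M f^*\,dt\,dy\le\|F\|_1 .$$
Letting $\psi$ concentrate and using Fatou's lemma proves \eqref{flux}.

In the next two steps, $\|\cdot\|$ is the $L^1$ norm over all times at fixed $y$, and $P=P(y+1,y)$. By \eqref{duh},
\begin{equation}\label{step}
f(y+1)=Pf(y)+q(y),\qquad \sup_y\|f(y)\|\le[f]_-,\qquad \int\|q(y)\|\,dy\le[f]_- .
\end{equation}
The same holds for $f^*$, with $q\ge0$. We shall also use the following telescoping bound. If $\Psi,D,R\ge0$ and $\pm(\Psi(y+1)-\Psi(y))\le R(y)-D(y)$ for one fixed choice of sign, then
\begin{equation}\label{tel}
\int D\,dy\le\sup\Psi+\int R\,dy .
\end{equation}

{\bf Step 3: Waves of the Same Family.}\quad Let $Y=f\wedge\tilde f$ and $N=[f]_-[\tilde f]_-$. By \eqref{step},
$$Y(y+1)=(P\otimes P)Y(y)+R(y),\qquad \sup_y\|Y\|+\int\|R\|\,dy\le6N .$$

We first claim that there are absolute constants $\nu\in(0,1]$ and $\ell>0$ such that
\begin{equation}\label{lyap}
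\iint\phi(t_1-t_2)\,dP_r(t_1)\,dP_s(t_2)\ge(1+\nu)\phi(r-s)-2\cdot\mathbf 1_{|r-s|\le\ell}.
\end{equation}
Suppose first that $\lambda\equiv1$, and divide the left side by $\phi(r-s)$. As $|r-s|\to\infty$, dominated convergence shows that the quotient tends to
$$\iint e^{(t_1-t_2)/4}\,dP_0^0(t_1)\,dP_0^0(t_2).$$
This number exceeds $1$ by Jensen's inequality. So the quotient is at least $1+2\nu$ for $|r-s|>\ell$, with suitable $\nu$ and $\ell$. For general $\lambda$ the quotient changes by $O(\eta_0)$, by \eqref{close}. Choosing $\eta_0$ small proves \eqref{lyap}.

Next we use Doeblin's argument. If $|r-s|\le\ell$, then by \eqref{minor} the measures $P_r$ and $P_s$ dominate a common measure $\mu$ of mass $m=m(\ell)>0$. The part $\mu\otimes\mu$ cancels in $P_r\wedge P_s$, whose total variation is therefore at most $2(1-m^2)$. Since $Y$ is antisymmetric,
$$(P\otimes P)Y=\frac12\iint Y(r,s)\,P_r\wedge P_s\,dr\,ds .$$
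Writing $D_\ell=\iint_{|r-s|\le\ell}|Y|\,dr\,ds$, we obtain
$$\|Y(y+1)\|\le\|Y(y)\|-m^2D_\ell(y)+\|R(y)\| .$$
Thus $\int D_\ell\,dy\lesssim N$ by \eqref{tel}.

Finally, let $\Psi=\iint(2-\phi(r-s))|Y|\,dr\,ds$. The positivity of $P$ and \eqref{lyap} give
$$\Psi(y+1)\le\Psi(y)-\nu\iint\phi(r-s)|Y(y)|\,dr\,ds+2D_\ell(y)+2\|R(y)\| .$$
A second use of \eqref{tel} yields \eqref{same}.

{\bf Step 4: Waves of Opposite Families.}\quad Now let $\tilde f$ be a plus-wave. Its majorant satisfies
$$\tilde f^*(y)=\tilde P\tilde f^*(y+1)+\tilde q(y),$$
where $\tilde P$ and $\tilde q$ have the same properties as $P$ and $q$. Let $\vartheta(r)=\int_{-\infty}^r\phi$, so that $0\le\vartheta\le8$. Put
\begin{align*}
\Psi(y)&=\iint\vartheta(r-s)f^*(r,y)\tilde f^*(s,y)\,dr\,ds,\\
D(y)&=\iint\phi(r-s)f^*(r,y)\tilde f^*(s,y+1)\,dr\,ds .
\end{align*}
By \eqref{minor} and the monotonicity of $\vartheta$, there is $\nu'>0$ with
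$$\int\vartheta(t-s)\,dP_r(t)\ge\vartheta(r-s)+\nu'\phi(r-s),\qquad \int\vartheta(r-t)\,d\tilde P_s(t)\le\vartheta(r-s).$$
Expressing both $\Psi(y+1)$ and $\Psi(y)$ through $f^*(y)$ and $\tilde f^*(y+1)$, we get
$$\Psi(y+1)-\Psi(y)\ge\nu'D(y)-8[f]_-\|\tilde q(y)\| .$$
So $\int D\,dy\lesssim[f]_-[\tilde f]_+$ by \eqref{tel}. By the first bound in \eqref{close},
$$\iint\phi(r-s)f^*(r,y)\tilde f^*(s,y)\,dr\,ds\lesssim D(y)+[f]_-\|\tilde q(y)\| .$$
Integration in $y$ gives \eqref{opp}.
\end{proof}

We turn to the coupled system \eqref{e3g}. The coupling is not small, and the cross term is needed here.

\begin{Proposition}\label{p2}
Let $\bar\ka\in L^1(\R)$ be real. There is $\eta_1\in(0,\eta_0]$ with the following property. Suppose that, for some $\e>0$,
$$\|\ka-\e\bar\ka(\e\,\cdot)\|_{L^1}+\|\lambda-1\|_{L^\infty}+\|\lambda_t\|_{\infty,1}\le\eta_1 .$$
Let $g_\pm$ be causal solutions of \eqref{e3g}, with arbitrary sources $F_\pm$, such that $|g_\pm|_T\to0$ as $|y|\to\infty$. Then
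$$H:=\|g_+\|_{\infty,1}+\|g_-\|_{\infty,1}\le C\big(\|F_+\|_1+\|F_-\|_1\big).$$
The constants $\eta_1$ and $C$ depend only on $\bar\ka$.
\end{Proposition}

\begin{proof}
Take $\ka_1$ and $\beta$ as in Lemma \ref{ric}; the choice of $\ka_1$ will be made at the end. Let $\ka_1$ be supported in $y<L$, and put
$$K_1=\int_{-\infty}^L\|z\beta(y)\|_\W\,dy<\infty .$$
Replace $\ka_1$, $\beta$ and $L$ by $\e\ka_1(\e y)$, $\beta(\e y,z/\e)$ and $L/\e$. This preserves \eqref{ric1}, $\|\ka_1\|_{L^1}$ and $K_1$, and we keep the same notation.

{\bf Step 1: The Cross Term.}\quad By the previous proof, $e^{-\xi\cL_0}$ is convolution with a probability measure on $[0,\infty)$. For $\varphi\in\W$, the operator
$$\varphi(\cL_0)=\varphi_0+\int_0^\infty\varphi_1(\xi)e^{-\xi\cL_0}\,d\xi$$
is therefore convolution with a measure of total variation at most $\|\varphi\|_\W$. The Laplace transform of that measure is $\varphi(z/\sqrt{1+z})$. Hence $\cR(y)=\beta(y,\cL_0)$ commutes with $\p_t$ and $\M_0$, and
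\begin{equation}\label{R}
\begin{gathered}
\cR_y=-2\cL_0\cR+\ka_1-\ka_1\cR^2,\\
|\cR f|_T\le K_0|f|_T,\qquad |\cL_0\cR f|_T\le\|z\beta\|_\W|f|_T .
\end{gathered}
\end{equation}
Define
$$\tilde g=g_--\cR g_+,\qquad \tilde F_\pm=F_\pm+(\ka-\ka_1)g_\mp .$$
From \eqref{e3g} and \eqref{R} we obtain
\begin{subequations}
\begin{align}
\p_y\tilde g+\cL\tilde g&=-\ka_1\cR\tilde g+\tilde F_--\cR\tilde F_+-\mathcal Eg_+,\label{t1}\\
\p_yg_+-\cL g_+&=\ka_1\cR g_++\ka_1\tilde g+\tilde F_+,\label{t2}
\end{align}
\end{subequations}
where $\mathcal E=\cR\p_t\D+\p_t\D\cR$, because $\cL-\cL_0=\p_t\D$. Apart from the errors, this system is triangular.

{\bf Step 2: Effect of the Variable Coefficient.}\quad We claim that
\begin{equation}\label{err}
|\mathcal Ef|_T\le C\eta_1\|z\beta\|_\W|f|_T
\end{equation}
with an absolute constant $C$. Since $\M_0^2(1+\p_t)$ is the identity,
$$\cR\p_t\D=(\cL_0\cR)\,\M_0(1+\p_t)\D .$$
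This part of $\mathcal E$ is bounded by \eqref{D} and \eqref{R}.

For the other part, let $\psi=\M_0^2\cR f$. Then $\cR f=\psi+\psi_t$ and $\psi_t=\M_0\cL_0\cR f$. As $\psi$ is causal,
$$\sup_t|\psi|\le|\psi_t|_T\le\|z\beta\|_\W|f|_T .$$
Now
$$\p_t\D\cR f=\D\psi_t+\M_t\psi+\p_t\D\psi_t,$$
and \eqref{D} gives \eqref{err}. Only the total variation of $\lambda$ in time has been used, so steep fronts do no harm.

{\bf Step 3: Damping Effect.}\quad Put $\Phi=\|\tilde F_+\|_1+\|\tilde F_-\|_1$ and $n=\|\ka_1\|_{L^1}$. Applying \eqref{l1} and Gronwall's inequality to \eqref{t1}, we get
$$\sup_{y\le L}|\tilde g|_T\le e^{K_0n}\big((1+K_0)\Phi+C\eta_1K_1H\big).$$
The same argument, run backward in \eqref{t2}, gives
$$\|g_+\|_{\infty,1}\le e^{K_0n}\Big(n\sup_{y\le L}|\tilde g|_T+\Phi\Big).$$
The equation for $g_-$ gives $\|g_-\|_{\infty,1}\le n\|g_+\|_{\infty,1}+\Phi$. Consequently,
$$H\le C_*\Big(\|F_+\|_1+\|F_-\|_1+\big(\|\ka-\ka_1\|_{L^1}+\eta_1K_1\big)H\Big).$$
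Here $C_*$ depends only on $K_0$ and $\|\bar\ka\|_{L^1}+r_0$, and not on the choice of $\ka_1$.

Choose the undilated $\ka_1$ within $\min\{r_0,1/(4C_*)\}$ of $\bar\ka$ in $L^1$. This fixes $K_1$. Then choose $\eta_1$ with $C_*\eta_1(1+K_1)\le\frac14$. The last term is at most $H/2$ and can be absorbed.
\end{proof}

\section{Global Existence for Initial Data Near an Equilibrium}

Let $U$ be the solution of \eqref{e2}, with $\e=1$ after the dilation. For $T<T^*$, define
$$H=\sum_\pm\|g_\pm\|_{\infty,1},\qquad X(T)=H+\sum_\pm\big(\|F_\pm\|_1+\|G_\pm\|_1\big).$$
The function $X$ is continuous and nondecreasing, and $X(0)=0$. Let
$$T_0=\sup\{T<T^*:\ X(T)\le\Gamma_0\delta\},$$
where $\Gamma_0\ge1$ will be chosen below. We show that $T_0=\infty$ when $\delta$ is small. Fix $T<T_0$. As long as $\Gamma_0\delta$ is below a fixed threshold, none of the constants that follow depends on $\Gamma_0$.

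By \eqref{gh},
\begin{equation}\label{inv}
\begin{aligned}
2A&=h_++h_-,&2\N A&=g_++g_-,\\
2B&=g_+-g_-,\qquad&2\M B&=h_+-h_- .
\end{aligned}
\end{equation}
In particular $|b|_T\lesssim H$ for every $x$. While the state stays near its initial value, $|\lambda-1|\le\frac14$, and \eqref{ab} bounds the time integrals of $|v_t|$ and $|e_t|$ by $CH$. By continuity in $t$, the state stays near its initial value on all of $[0,T]$. Thus, for every $x$,
\begin{equation}\label{tv}
\begin{gathered}
|a|_T+|b|_T+|w|_T+|w_t|_T+|\lambda_t|_T\lesssim H,\\
|U-U_0|+|\sigma-\sigma_0|+|\lambda-1|\lesssim H .
\end{gathered}
\end{equation}
Together with \eqref{kap}, this shows that Propositions \ref{p1} and \ref{p2} apply. Since $\|\ka\|_{L^1}\lesssim1$, the equations \eqref{e3} give
\begin{equation}\label{br}
[g_\pm]_\pm+[h_\pm]_\pm\lesssim X .
\end{equation}

To estimate $F_\pm$ and $G_\pm$ we need the spatial derivative of $\lambda$, which contains the entropy waves. We state the relevant lemma in a form that will also serve in Section 6.

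\begin{Lemma}\label{ent}
Let $\p$ be either $\p_x$ or the derivative, at fixed $(t,x)$, with respect to a parameter on which $U_0$ depends smoothly. Put
$$\hat b=\p\sigma-(1-\chi)\p\sigma_0,\qquad \zeta=\p(v-v_0),\qquad \Theta=\p(e-e_0)-\sigma\zeta .$$
Then $\zeta=c_0^{-2}\J(\hat b+\rho)$, where $\rho$ and $\Theta$ are causal and, for every $x$,
\begin{equation}\label{om}
\begin{split}
|\rho_t|_T+|\Theta_t|_T\lesssim{}&|\p\sigma_0|+H\big(|\p v_0|+|\p e_0|\big)\\
&+\int_0^T\!\!\int_0^T\phi(r-s)|\hat b\wedge b|\,dr\,ds .
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
Apply $\p$ to $c_0^2w=\sigma+p(v,e)$, and use $\p\sigma_0=-p_v^0\p v_0-p_e^0\p e_0$, where the superscript $0$ denotes evaluation at $(v_0,e_0)$. We obtain $c_0^2(\p_t+\lambda)\zeta=\hat b+\rho$ with
$$\rho=-\chi\p\sigma_0+p_e\Theta+(p_v-p_v^0)\p v_0+(p_e-p_e^0)\p e_0-2c_0(\p c_0)w .$$
By \eqref{tv},
$$|\rho_t|_T\lesssim|\p\sigma_0|+H\big(|\p v_0|+|\p e_0|\big)+|\Theta_t|_T .$$
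On the other hand, $e_t=\sigma w$ implies
$$\Theta_t=(\p\sigma)w-b\zeta=c_0^{-2}\big(\hat b\,\J b-b\,\J\hat b\big)+(1-\chi)(\p\sigma_0)w-c_0^{-2}b\,\J\rho .$$
The expression $\hat b\,\J b-b\,\J\hat b$ equals $\int_0^tE(t,s)(\hat b\wedge b)(t,s)\,ds$. The last two terms have norm $|\cdot|_T$ at most $CH(|\p\sigma_0|+|\rho_t|_T)$. Since $H$ is small, \eqref{om} follows.
\end{proof}

Take $\p=\p_x$, and let $\omega(x)$ be the right side of \eqref{om}. In this case $\hat b=a$, and $a\wedge b=A\wedge B$. By \eqref{inv},
\begin{align*}
4A\wedge B&=(h_++h_-)\wedge(g_+-g_-),\\
4(A\otimes\N A-B\otimes\M B)&=(h_++h_-)\otimes(g_++g_-)-(g_+-g_-)\otimes(h_+-h_-).
\end{align*}
In both lines, the terms with equal signs combine into the wedges $h_\pm\wedge g_\pm$. All other terms are products of waves of opposite signs. Hence \eqref{same}, \eqref{opp}, \eqref{br} and \eqref{data} yield
\begin{equation}\label{wr}
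\|A\wedge B\|_\star+\|A\otimes\N A-B\otimes\M B\|_\star\lesssim X^2,\qquad \|\omega\|_{L^1}\lesssim\delta+X .
\end{equation}

Next we compute the derivatives of $\lambda=\cC(v,e,\sigma)/c_0^2$. We have $\lambda_t=\cT b$, where
$$\cT=c_0^{-2}\cC_\sigma+c_0^{-4}(\cC_v+\sigma\cC_e)\J .$$
At $t=0$ we have $\lambda_x=0$. Subtracting this identity and using \eqref{tv}, we find
$$\lambda_x=c_0^{-2}\Big((\cC_v+\sigma\cC_e)\zeta+\cC_e\Theta+\cC_\sigma(a-\chi\sigma_0')\Big)+O\big(H(|v_0'|+|e_0'|)\big).$$
By Lemma \ref{ent}, this equals $\cT a+O(\omega)$. Therefore
\begin{equation}\label{lam}
\lambda_t=c_0^{1/2}\cT B,\qquad \lambda_y=c_0^{1/2}\cT A+O(\omega).
\end{equation}
The same operator $\cT$ occurs in both formulas, and it is bounded for $\|\cdot\|_\star$.

We claim that, for any causal $\hat A$ and $\hat B$,
\begin{align}
\|\M_y\hat B-\M_t\hat A\|_1&\lesssim\|A\otimes\hat B-B\otimes\hat A\|_\star+\|\omega\|_{L^1}\|\hat B\|_{\infty,1},\label{s1}\\
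\|\N_y\hat A-\N_t\J\hat B\|_1&\lesssim\|A\otimes\N\hat A-B\otimes\M\hat B\|_\star+\|\omega\|_{L^1}\|\hat A\|_{\infty,1}.\label{s2}
\end{align}
To see this, use Proposition \ref{p21}(ii) and integrate first in $t$. For $s<r$,
$$\int_r^\infty M(t,s)\,dt\lesssim e^{-\frac34(r-s)},\qquad \int_r^\infty\frac{M(t,s)}{t-s}\,dt\lesssim\frac{e^{-\frac34(r-s)}}{\sqrt{r-s}} .$$
Both kernels are integrable in $r$, which takes care of the terms $O(\omega)$ in \eqref{lam}. In \eqref{s1}, what remains of $\lambda_y(r)\hat B(s)-\lambda_t(r)\hat A(s)$ is
$$c_0^{1/2}(\cT\otimes1)(A\otimes\hat B-B\otimes\hat A),$$
so \eqref{s1} follows. In \eqref{s2}, what remains of $\lambda_y(r)\hat A(s)-\lambda_t(r)\J\hat B(s)$ is
$$c_0^{1/2}(\cT\otimes\M)(A\otimes\N\hat A-B\otimes\M\hat B).$$
Here the factor $\M$ removes the singularity of the kernel, because
$$\int_{s'}^r\frac{e^{-\frac34(r-s)}}{\sqrt{r-s}}\,M(s,s')\,ds\le\sqrt\pi\,e^{-\frac34(r-s')} .$$
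This proves \eqref{s2}.

By \eqref{data} and $\N=\M(\p_t+\lambda)$, the terms of \eqref{FG} containing $f_1$ or $f_2$ have norm $\|\cdot\|_1$ at most $C\delta$. Taking $(\hat A,\hat B)=(A,B)$ in \eqref{s1}--\eqref{s2} and using \eqref{wr}, we obtain
$$\sum_\pm\big(\|F_\pm\|_1+\|G_\pm\|_1\big)\lesssim\delta+X^2 .$$
Proposition \ref{p2} gives the same bound for $H$. Thus
$$X(T)\le C_1\big(\delta+X(T)^2\big)$$
for a constant $C_1\ge1$. Take $\Gamma_0=2C_1$, and let $\delta$ be so small that the preceding smallness conditions hold and $\Gamma_0^2\delta\le\frac12$. Then $X(T)\le\frac34\Gamma_0\delta$ for all $T<T_0$. If $T_0<T^*$, this contradicts the continuity of $X$. Hence $T_0=T^*$, and \eqref{tv} with the continuation criterion gives $T^*=\infty$.

It remains to bound the variation in $x$. From \eqref{flux} and \eqref{br},
$$\sup_t\|h_\pm(t)\|_{L^1}=\sup_t\|\M g_\pm(t)\|_{L^1}\lesssim\delta .$$
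By \eqref{inv} and $w=c_0^{-3/2}\M(\M B)$, the same bound holds for $a$ and $w$. Lemma \ref{ent} and \eqref{wr} then give it for $\zeta$ and $\Theta$, while $\p_x(u-u_0)=w-\chi u_0'$. Together with \eqref{tv}, this proves
\begin{equation}\label{unif}
\sup_{t\ge0}\Big(\|U(t)-U_0\|_{BV}+\|U_t(t)\|_{L^1}\Big)+\sup_x\int_0^\infty|U_t|\,dt\lesssim\delta .
\end{equation}
These norms are invariant under \eqref{si}. So \eqref{unif} holds for \eqref{e2} in the original variables, for every $\e>0$.

Now let $U_0$ be as in Theorem \ref{MT}. Choose smooth functions $\bar U^\e$, constant near each of $\pm\infty$, with $\|\bar U^\e-\bar U\|_{BV}\le\e$. Let $\varrho_\e$ be a standard mollifier. Let $\psi\in C_c^\infty(\R)$ be equal to $1$ near $0$, with $0\le\psi\le1$ and $\TV(\psi)=2$. Put
\begin{equation}\label{app}
U_0^\e=\bar U^\e+\psi(\e x)\,\varrho_\e*(U_0-\bar U).
\end{equation}
Then $U_0^\e\to U_0$ in $L^1_{loc}$, and \eqref{small} holds with $3\delta+\e$ in place of $\delta$.

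By \eqref{unif} and the theorems of Helly and Arzel\`a--Ascoli, the corresponding solutions $U^\e$ are relatively compact in $C([0,\infty);L^1_{loc})$, with the topology of locally uniform convergence in time. Every limit $U$ as $\e\to0$ satisfies \eqref{ic}, and it satisfies \eqref{m1} and \eqref{m2} by lower semicontinuity. For $t\ge\e$, the system \eqref{e2} gives
$$v_t=u_x,\qquad u_t=\sigma_x,\qquad \big(e+\tfrac12u^2\big)_t=(\sigma u)_x,\qquad S_t=\e S_ec_0^2v_t^2\ge0 .$$
Moreover, $\|\sigma+p\|_{L^1}\lesssim\e$ for every $t$, by \eqref{e2c} and \eqref{unif}. Hence $U$ is an entropy solution.

Finally, for every bounded interval $I$, \eqref{unif} shows that $t\mapsto U(t)\in L^1(I)$ has finite variation on $[0,\infty)$. Thus $U(t)$ converges in $L^1_{loc}$ as $t\to\infty$. The limit is a stationary weak solution, so its velocity and pressure are constant. This proves all of Theorem \ref{MT} except \eqref{m3}.

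\section{Continuous Dependence}

Take two data as in Theorem \ref{MT}, regularize them by \eqref{app}, and join the results by a straight segment. Every point of the segment satisfies \eqref{small} with $\delta=3\eta+\e$, so Section 5 applies to it. Let $\p$ be the derivative along the segment, and note that $\p U_0$ has compact support. We claim that the solutions of \eqref{e2} satisfy
\begin{equation}\label{lin}
\|\p U(t)\|_{L^1}\lesssim N:=\|\p U_0\|_{L^1},\qquad t\ge0 .
\end{equation}
Both sides scale in the same way, so we again set $\e=1$ and fix $T>0$.

Let $\hat b,\zeta,\Theta,\rho$ be as in Lemma \ref{ent}, and put $\hat a=\p u-(1-\chi)\p u_0$. Differentiating \eqref{e2}, we get
$$\hat a_x=\zeta_t=c_0^{-2}\p_t\J(\hat b+\rho),\qquad \hat b_x=\hat a_t-\chi'\p u_0 .$$
Thus $\hat A=c_0^{1/2}\hat a$ and $\hat B=c_0^{-1/2}\hat b$ are causal solutions of \eqref{AB} with
$$\hat f_1=c_0^{-1/2}\p_t\J\rho=c_0^{-1/2}\J(\rho_t-\lambda_t\J\rho),\qquad \hat f_2=-c_0^{1/2}\chi'\p u_0 .$$
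Define $\hat g_\pm$, $\hat h_\pm$ and $\hat F_\pm$ from them by \eqref{gh} and \eqref{FG}, and let
$$\hat X=\sum_\pm\big(\|\hat g_\pm\|_{\infty,1}+\|\hat F_\pm\|_1\big)<\infty .$$
Then $\hat g_\pm$ solve \eqref{e3g} with sources $\hat F_\pm$, and $[\hat g_\pm]_\pm\lesssim\hat X$.

Since $4\hat B\wedge B=(\hat g_+-\hat g_-)\wedge(g_+-g_-)$, Proposition \ref{p1} gives $\|\hat B\wedge B\|_\star\lesssim\delta\hat X$. By Lemma \ref{ent}, \eqref{tv} and $\N\J=\M$,
\begin{equation}\label{c1}
\|\rho_t\|_1+\|\Theta_t\|_1+\|\N\hat f_1\|_1+\|\hat f_2\|_1\lesssim N+\delta\hat X .
\end{equation}
Next, we have
$$4(A\otimes\N\hat A-B\otimes\M\hat B)=(h_++h_-)\otimes(\hat g_++\hat g_-)-(g_+-g_-)\otimes\M(\hat g_+-\hat g_-).$$
The terms with opposite signs are controlled by \eqref{opp}. Since $h_\pm=\M g_\pm$, those with equal signs are
$$h_\pm\otimes\hat g_\pm-g_\pm\otimes\M\hat g_\pm=h_\pm\wedge\hat g_\pm+(1\otimes\M)(\hat g_\pm\wedge g_\pm),$$
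and they are controlled by \eqref{same}. Hence \eqref{s2} and \eqref{wr} give
$$\|\N_y\hat A-\N_t\J\hat B\|_1\lesssim\delta\hat X .$$
Combining this with \eqref{c1} and Proposition \ref{p2}, we obtain $\hat X\lesssim N+\delta\hat X$. For small $\delta$, it follows that $\hat X\lesssim N$ uniformly in $T$.

By \eqref{flux}, $\sup_t\|\hat h_\pm(t)\|_{L^1}\lesssim N$. This bounds $\hat a$ and $\J\hat b$ in $L^1$ at every time, and \eqref{c1} bounds $\J\rho$ and $\Theta$. Since
$$\p v=\p v_0+\zeta,\qquad \p u=\hat a+(1-\chi)\p u_0,\qquad \p e=\p e_0+\Theta+\sigma\zeta,$$
the claim \eqref{lin} follows. Integrating along the segment and recalling \eqref{app}, we get
$$\|U^{1,\e}(t)-U^{0,\e}(t)\|_{L^1}\lesssim\|U_0^{1,\e}-U_0^{0,\e}\|_{L^1}\le\|U_0^1-U_0^0\|_{L^1}.$$

To select the limits for all data at once, fix a free ultrafilter on the sequence $\e=1/n$, and assign to $U_0$ the limit of $U^\e$ along it. This limit exists by the compactness established in Section 5. For any two data, the pair of limits is attained along a common subsequence. Fatou's lemma gives \eqref{m3}, and the proof of Theorem \ref{MT} is complete.

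\begin{thebibliography}{99}

\bibitem{AC} D. Amadori and A. Corli, On a model of multiphase flow, \emph{SIAM J. Math. Anal.} 40 (2008), 134--166.

\bibitem{BW} R. Bellman and G. M. Wing, \emph{An Introduction to Invariant Imbedding}, Wiley, New York, 1975.

\bibitem{BB} S. Bianchini and A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, \emph{Ann. of Math.} 161 (2005), 223--342.

\bibitem{Br} A. Bressan, One dimensional hyperbolic conservation laws: past and future, arXiv:2310.16707.

\bibitem{BG} A. Bressan and G. Guerra, Unique solutions to hyperbolic conservation laws with a strictly convex entropy, arXiv:2305.10737.

\bibitem{BLY} A. Bressan, T.-P. Liu and T. Yang, $L^1$ stability estimates for $n\times n$ conservation laws, \emph{Arch. Ration. Mech. Anal.} 149 (1999), 1--22.

\bibitem{CKV} G. Chen, M.-J. Kang and A. F. Vasseur, From Navier--Stokes to BV solutions of the barotropic Euler equations, arXiv:2401.09305.

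\bibitem{CS} A. Corli and M. Sabl\'e-Tougeron, Stability of contact discontinuities under perturbations of bounded variation, \emph{Rend. Sem. Mat. Univ. Padova} 97 (1997), 35--60.

\bibitem{Daf} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, Berlin, 2016.

\bibitem{Daf2} C. M. Dafermos, Redistribution of damping in viscoelasticity, \emph{Comm. Partial Differential Equations} 38 (2013), 1274--1286.

\bibitem{Da} R. Danchin, Global existence in critical spaces for compressible Navier--Stokes equations, \emph{Invent. Math.} 141 (2000), 579--614.

\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, Berlin, 1987.

\bibitem{GRS} I. Gelfand, D. Raikov and G. Shilov, \emph{Commutative Normed Rings}, Chelsea, New York, 1964.

\bibitem{Gl} J. Glimm, Solutions in the large for nonlinear hyperbolic systems of equations, \emph{Comm. Pure Appl. Math.} 18 (1965), 697--715.

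\bibitem{HW} X. Hu and H. Wu, Global solution to the three-dimensional compressible flow of liquid crystals, \emph{SIAM J. Math. Anal.} 45 (2013), 2678--2699.

\bibitem{Je} H. K. Jenssen, Blowup for systems of conservation laws, \emph{SIAM J. Math. Anal.} 31 (2000), 894--908.

\bibitem{Le} M. Lewicka, Well-posedness for hyperbolic systems of conservation laws with large BV data, \emph{Arch. Ration. Mech. Anal.} 173 (2004), 415--445.

\bibitem{Liu} T.-P. Liu, Solutions in the large for the equations of nonisentropic gas dynamics, \emph{Indiana Univ. Math. J.} 26 (1977), 147--177.

\bibitem{Pr} J. Pr\"uss, \emph{Evolutionary Integral Equations and Applications}, Birkh\"auser, Basel, 1993.

\bibitem{Sc} S. Schochet, Sufficient conditions for local existence via Glimm's scheme for large BV data, \emph{J. Differential Equations} 89 (1991), 317--354.

\bibitem{Te} B. Temple, Solutions in the large for the nonlinear hyperbolic conservation laws of gas dynamics, \emph{J. Differential Equations} 41 (1981), 96--161.

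\bibitem{TY} B. Temple and R. Young, The large time stability of sound waves, \emph{Comm. Math. Phys.} 179 (1996), 417--466.

\end{thebibliography}

\end{document}
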